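\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\usepackage[breaklinks=true,bookmarks=false]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tb}{t_{\mathbf{b}}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\Qg}{Q_{\mathrm{gain}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
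\newcommand{\e}{\varepsilon}

\begin{document}
\title{The Boltzmann equation with an evaporating free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a hard sphere vapor in three dimensions whose interface with its condensed phase is a free surface, moved by evaporation and condensation according to Kelvin's law. We prove local well-posedness for large data and smooth interfaces of any shape. We also prove that an equilibrium is exponentially stable, up to translations, if its second variation is positive. This covers flat layers, and it covers droplets and bubbles under an explicit condition on the radius.
\end{abstract}

\maketitle

\section{Introduction}

A vapor in contact with its own condensed phase has no prescribed container. Molecules that reach the interface condense, others evaporate from it, and the interface moves by the difference. When the mean free path is comparable to the size of the interface, the vapor obeys the Boltzmann equation
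\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad x\in\Omega(t),\ v\in\R^3,
\end{equation}
in a region $\Omega(t)$ which is itself unknown. We work in a periodic box $\T=\R^3/(\ell\mathbb{Z})^3$ of any size, with hard sphere collisions:
\begin{gather*}
Q(F_1,F_2)=\Qg(F_1,F_2)-\nu(F_1)F_2,\qquad \nu(F_1)=2\pi\int_{\R^3}|v-u|F_1(u)\dd u,\\
\Qg(F_1,F_2)=\int_{\R^3}\int_{\mathbb{S}^2}|(v-u)\cdot\omega|F_1(u')F_2(v')\dd\omega\dd u,
\end{gather*}
where $u'-u=v-v'=[(v-u)\cdot\omega]\omega$.

The condensed phase fills the rest of the box. It is at rest, and it has density $\rho_c$ and temperature one. On $\Gamma(t)=\partial\Omega(t)$, let $n_\Gamma$ be the normal pointing out of the vapor, $V_\Gamma$ the normal velocity, and $H=-\operatorname{div}n_\Gamma$ the mean curvature. A droplet of radius $R$ has $H=2/R$. The complete condensation condition \cite{S} and the balance of mass read
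\begin{align}
F&=\rho(H)\mu(v)\quad\text{if } v\cdot n_\Gamma<V_\Gamma,\qquad \mu(v):=(2\pi)^{-3/2}e^{-|v|^2/2},\label{BC}\\
\rho_cV_\Gamma&=-\int_{\R^3}(v\cdot n_\Gamma-V_\Gamma)F\dd v.\label{stefan}
\end{align}
The saturation density $\rho$ is any smooth positive function with $\rho'>0$, for instance Kelvin's law $\rho(H)=\rho_0e^{\sigma H}$. If the incident molecules are frozen at a constant Maxwellian, \eqref{stefan} reduces to a curvature flow; this is how Mullins \cite{M} obtained his equation for evaporation and condensation. The full system \eqref{BE}--\eqref{stefan} is the kinetic counterpart of the Stefan problem with surface tension. We refer to \cite{S,RLS} for the role of kinetic effects in the evaporation of small droplets.

For the Stefan problem, local well-posedness and the stability of planes and spheres are known \cite{EPS,HG,H,PSZ}. On the kinetic side, the rigorous theory of evaporation and condensation keeps the interface fixed \cite{BGS,LY,BG}. Moving boundaries have been treated for rigid bodies in a collisionless gas \cite{CMP} and for a plate with a prescribed motion \cite{DZ}. The closest result is that of Chang--Duan--Liu \cite{CDL}. They prove global well-posedness near equilibrium for a piston in one space dimension, where the free boundary is a point that solves an ordinary differential equation, and they note that kinetic free boundary problems remain largely open. To our knowledge the following question has not been answered:
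\begin{center}
\emph{Is the Boltzmann equation well posed when the shape of its boundary is unknown?}
\end{center}

The obstacle is regularity. The usual treatment of a free boundary maps the domain to a fixed one, and then needs derivatives of $F$ to compare two solutions. In a fixed strictly convex domain there are weighted $C^1$ estimates \cite{GKTT,CK1} and $W^{1,p}$ estimates for $p<3$ \cite{CK2}. The vapor around a droplet does not occupy a convex domain, and even a convex wall that accelerates is concave for slow molecules. In non-convex domains $F$ can be discontinuous \cite{K}, and the bounds on its gradient are in $BV$ \cite{GKTT2}.

We answer the question for \eqref{BE}--\eqref{stefan}, with no assumption of convexity or symmetry.

\begin{theorem}[Informal statement]\label{thm:informal}
Let the initial interface be any smooth closed surface, and let the initial vapor be smooth, Gaussian in $v$, and less dense than the condensed phase at the interface. Then \eqref{BE}--\eqref{stefan} has a unique solution for a short time.

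Consider next a droplet of radius $R<\ell/2$ in its saturated vapor, and suppose that
\begin{equation}\label{droplet}
2\pi R^4\big(\rho_c-\rho(2/R)\big)>\rho'(2/R)\Big(\ell^3-\frac{4\pi}{3}R^3\Big).
\end{equation}
Then every small smooth perturbation with the same total mass generates a global solution, which converges exponentially fast to a translate of this equilibrium.
\end{theorem}

The proof does not differentiate $F$. It rests on two estimates for the flux of molecules that arrive at the interface. First, this flux depends in a Lipschitz way on the point of observation and on the interface. The reason is that the velocities whose ray hits one surface and misses a nearby one form a thin layer, and the flux gives little weight to short rays. Second, near an equilibrium, the nonlocal part of the flux is more regular than the curvature, uniformly in time. For this we use a finite difference form of two devices of Chen--Kim \cite{CK1,CK2}: a shift in $x$ is traded for a shift in $v$, and velocities are parametrized by their exit time and position. The cancellation of grazing singularities by the flux weight also appears in \cite{GKTT,CK1,CK2}, and difference estimates outside a fixed convex obstacle appear in \cite{KL}. We treat the interface by maximal regularity, as in \cite{EPS,PSZ}. The final compactness argument follows the $L^2$--$L^\infty$ idea of Guo \cite{G}.

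\textbf{Notations.} We write $f\lesssim g$ if $f\le Cg$. Constants may always depend on $\rho$, $\rho_c$, the box, and the surface $\Sigma$ and exponent $p$ fixed below. We set $\lv=\sqrt{1+|v|^2}$, $b^\pm=\max\{\pm b,0\}$ and $a\wedge b=\min\{a,b\}$. Points of space-time are $z=(t,x)$, and $\bv=(1,v)$. H\"older norms are isotropic: time and space carry the same exponent.

\section{Results}

\subsection{Basic setting}

Fix an open set $\Omega_*\subset\T$ bounded by a smooth closed surface $\Sigma\neq\emptyset$ with outward normal $n$. Choose $r_0>0$ such that $x=y+rn(y)$, with $y=\pi(x)\in\Sigma$ and $|r|<5r_0$, are smooth coordinates. We describe the interface by a height function:
\[
\Gamma(t)=\{y+h(t,y)n(y):y\in\Sigma\},\qquad |h|<r_0 .
\]
Every smooth initial interface is of this form, since we may take $\Sigma=\Gamma(0)$. For $\zeta=(t,y)$ we call $z=(t,y+h(\zeta)n(y))$ the point above $\zeta$.

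Let $0\le\chi_0\le1$ be a cutoff equal to $1$ for $|r|\le3r_0$ and to $0$ for $|r|\ge4r_0$. Let $\tilde r\in C^\infty(\T)$ equal $r$ for $|r|\le3r_0$ and satisfy $|\tilde r|\ge3r_0$ elsewhere. We define
\begin{equation}\label{defd}
d=\chi_0(r)h(t,y)-\tilde r(x),\qquad g=\chi_0(r)\rho(H(t,y)),\qquad b(z,v)=-(\partial_t+v\cdot\nabla_x)d(z).
\end{equation}
Then $\Omega(t)=\{d>0\}$. On $\Gamma(t)$ we have $b=v\cdot\mathbf{n}-\partial_th=|\mathbf{n}|(v\cdot n_\Gamma-V_\Gamma)$, where $\mathbf{n}=-\nabla_xd$ satisfies $|\mathbf{n}|\ge1$.

For functions on $\R\times\Sigma$, $\nabla$ is the tangential gradient, $D=(\partial_t,\nabla)$, and
\[
U[h]=(h,\partial_th,\nabla h,\nabla^2h).
\]
The vector $\mathbf{n}$ is a smooth function of $(y,h,\nabla h)$. The curvature $H$ is a quasilinear elliptic operator in $h$. Its linearization at $h=0$ is $\cJ=\Delta_\Sigma+|\mathrm{II}|^2$, where $\mathrm{II}$ is the second fundamental form of $\Sigma$.

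We fix the exponents
\begin{equation}\label{exponents}
100\le p<\infty,\qquad \gamma=\frac3p,\qquad \alpha=\frac1{10},\qquad \theta=\frac1{1+\alpha},\qquad \alpha'=\frac{4\alpha}3-\gamma,
\end{equation}
so that $\gamma<\alpha<\alpha'$. On $\Sigma_T=[-1,T]\times\Sigma$ we use the norms
\[
\|h\|_{W_T}=\|U[h]\|_{L^p(\Sigma_T)},\qquad \|h\|_{X_T}=\|h\|_{W_T}+\|Dh\|_{W_T}.
\]
The Morrey and parabolic Sobolev embeddings give
\begin{equation}\label{embed}
\|h\|_{C^{1-\gamma}}+\|\nabla h\|_\infty\lesssim\|h\|_{W_T},\qquad \|U[h]\|_{C^{1-\gamma}}\lesssim\|U[h]\|_{W^{1,p}}\lesssim\|h\|_{X_T}.
\end{equation}
We call $h\in X_T$ \emph{admissible} if $|h|<r_0$ for $t\ge0$, and $h=h_0+t\dot h_0$ for $t\le0$ with smooth $h_0,\dot h_0$. The negative times serve only to keep the constants in \eqref{embed} bounded as $T\to0$.

For $t\ge0$ and $d(z)\ge0$, the backward hitting time is
\[
\tb(z,v)=\inf\{\tau\in(0,t]:d(z-\tau\bv)\le0\},\qquad \inf\emptyset=\infty .
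\]

\begin{definition}\label{def:solution}
Let $h$ be admissible on $[0,T]$. A \emph{vapor} for $h$ with initial value $F_0$ is a Borel function $F$, with $0\le F\lesssim e^{-\beta|v|^2}$ for some $\beta>0$, such that for all $v$ and all $z$ with $d(z)\ge0$, $0\le t\le T$,
\begin{equation}\label{mild}
F(z,v)=\one_{\tb\le t}\,g(z-\tb\bv)\mu(v)+\one_{\tb=\infty}F_0(x-tv,v)+\int_0^{t\wedge\tb}Q(F,F)(z-\tau\bv,v)\dd\tau .
\end{equation}
The pair $(F,h)$ is a \emph{solution} of \eqref{BE}--\eqref{stefan} if in addition, on $[0,T]\times\Sigma$,
\begin{equation}\label{G}
\cG[h]:=\rho_c\partial_th-\rho(H)\int b^-\mu\dd v+\int b^+F\dd v=0,
\end{equation}
where $b$ and $F$ are evaluated at the point above $(t,y)$.
\end{definition}

Integrating \eqref{mild} over the lines of direction $\bv$ gives the usual Green formula in $\{d>0\}$; the lines tangent to the boundary form a null set by the area formula. In particular a solution conserves the total mass
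\begin{equation}\label{mass}
\int_{\Omega(t)}\int_{\R^3}F\dd v\dd x+\rho_c|\T\setminus\Omega(t)| .
\end{equation}

\subsection{Main result}

Our initial data satisfy, for some $\beta_0>0$ and every multi-index $k$,
\begin{equation}\label{data}
h_0\in C^\infty(\Sigma),\quad |h_0|<r_0,\qquad 0\le F_0\in C^\infty(\T\times\R^3),\quad |\partial^k_{x,v}F_0|\le C_ke^{-\beta_0|v|^2}.
\end{equation}

\begin{theorem}\label{thm:local}
Assume \eqref{data} and
\begin{equation}\label{light}
\int_{\R^3}\max\{F_0,\rho(H)\mu\}\dd v<\rho_c\qquad\text{on }\Gamma(0).
\end{equation}
Then there are $T>0$ and a unique solution $(F,h)$ on $[0,T]$ with these data. If $(\tilde F,\tilde h)$ is another solution on $[0,T]$ with data as in \eqref{data}, and the vapors are extended by zero, then for all small $\beta>0$
\begin{equation}\label{lipschitz}
\begin{split}
&\|\tilde h-h\|_{W_T}+\|\tilde F-F\|_{L^1([0,T]\times\T\times\R^3)}\\
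&\qquad\le C\Big(\|(\tilde h-h)(0)\|_{C^2}+\|\partial_t(\tilde h-h)(0)\|_{C^2}+\|e^{\beta|v|^2}(\tilde F_0-F_0)\|_\infty\Big).
\end{split}
\end{equation}
Here $C$ depends on $(F,h)$, on $\beta$, and on bounds for $\|\tilde h\|_{X_T}$ and $e^{\beta|v|^2}(\tilde F+\tilde F_0+|\nabla_x\tilde F_0|)$.
\end{theorem}

\begin{remark}
The data need not be small, and $F_0$ need not be compatible with \eqref{BC}. Condition \eqref{light} makes \eqref{G} a forward parabolic equation for $h$.
\end{remark}

We turn to the long time behavior. If $\Sigma$ has constant mean curvature $H_*$, then $h=0$ and $F=M:=\rho_*\mu$, with $\rho_*=\rho(H_*)$, form an equilibrium. Its translate by a small $a\in\R^3$ is again an equilibrium, with height function $\bar h_a=a\cdot n+O(|a|^2)$. Set
\begin{equation}\label{Q}
\begin{gathered}
\cQ(u)=\int_\Sigma\big(|\nabla u|^2-|\mathrm{II}|^2u^2\big)+\frac{\rho_c-\rho_*}{\rho'(H_*)|\Omega_*|}\Big(\int_\Sigma u\Big)^2,\\
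\cK=\{a\cdot n:a\in\R^3\},\qquad w(v)=e^{|v|^2/3}.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:global}
Suppose that $\Sigma$ has constant mean curvature, $\Omega_*$ is connected, $\rho_*<\rho_c$, and
\begin{equation}\label{stable}
\cQ(u)>0\qquad\text{for all } u\in H^1(\Sigma)\setminus\cK .
\end{equation}
There are $\e_0,\lambda>0$ with the following property. Let the data satisfy \eqref{data}, have the same total mass \eqref{mass} as the equilibrium, and obey
\[
\e:=\|h_0\|_{C^5}+\sum_{|k|\le4}\|w\,\partial_{x,v}^k(F_0-M)\|_\infty\le\e_0 .
\]
Then the solution exists and is unique for all $t\ge0$, and for some $a\in\R^3$ with $|a|\lesssim\e$,
\begin{equation}\label{decay}
\|w(F(t)-M)\|_\infty+\|h(t)-\bar h_a\|_{C^2}+\|\partial_th(t)\|_\infty\lesssim\e e^{-\lambda t}.
\end{equation}
\end{theorem}

\begin{remark}
For a flat layer of vapor between two planes, $\mathrm{II}=0$ and \eqref{stable} always holds. On a sphere of radius $R$, the form $\cQ$ vanishes on harmonics of degree one and is positive on those of higher degree, so \eqref{stable} means $\cQ(1)>0$. For a droplet this is \eqref{droplet}, which says that the total mass of the equilibrium has positive derivative in $R$. For a bubble it is $3R(\rho_c-\rho_*)>2\rho'(-2/R)$. These are the analogues of the stability condition in \cite{H,PSZ}.
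\end{remark}

\begin{remark}
The assumption $\rho'>0$ is essential to our proof. We make no claim for zero surface tension, or when \eqref{stable} fails.
\end{remark}

\textbf{Outline.} Section \ref{sec:prelim} collects facts on rays, the collision operator and parabolic equations. Section \ref{sec:local} contains the Lipschitz estimate for the flux and the proof of Theorem \ref{thm:local}. Section \ref{sec:global} contains the uniform-in-time H\"older estimate and the proof of Theorem \ref{thm:global}.

\section{Preliminary}\label{sec:prelim}

\subsection{Properties of rays}

Rays are always lifted from $\T$ to $\R^3$.

\begin{lemma}\label{lem:geometry}
Let $h$ be admissible with $\|U[h]\|_{C^\alpha(\Sigma_T)}\le A$. The following hold with constants depending on $A$ but not on $T$.

\noindent{\rm(i)} There is $0<\kappa_0\le\frac12(1\wedge r_0)$ such that $n(y)\cdot\nabla_xd\le-\frac12$, at all times, within distance $\kappa_0$ of any point $y+rn(y)$ with $|r|\le2r_0$.

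\noindent{\rm(ii)} If $B$ is a ball of radius $\varrho\le1$, $0<\tau\le t$ and $0<s<1$, then
\[
\int_B|d(z-\tau\bv)|^{-s}\dd v\lesssim_s\varrho^{3-s}(1+\tau^{-s}).
\]

\noindent{\rm(iii)} If $\tb(z,v)\le\tau$, then $d(z)\lesssim\lv\tau$. If moreover $d(z)=0$, then $b(z,v)\lesssim\lv^2\tau^\alpha$.

\noindent{\rm(iv)} The map from $\tau>0$, $x'\in\Gamma(t-\tau)$ to $v=(x-x')/\tau$ has Jacobian given by
\[
\mathrm{d}v=|v\cdot n_\Gamma-V_\Gamma|\,\tau^{-3}\dd\tau\dd S(x').
\]
\end{lemma}

\begin{proof}
We have $\partial_rd=-1$ for $|r|\le3r_0$, and $|d|\ge2r_0$ elsewhere. Since $\nabla_xd$ is bounded, this gives (i). It also shows that the integral of $|d|^{-s}$ over a ball of radius $\tau\varrho$ is at most $C(\tau\varrho)^{3-s}+C(\tau\varrho)^3$, which is (ii).

The first part of (iii) holds because $d$ is Lipschitz. For the second, put $\psi(s)=d(z-s\bv)$, so that $\psi'(0)=b(z,v)$. If $\tb=0$, then $b\le0$. Otherwise $\psi'$ vanishes somewhere in $(0,\tb)$ by Rolle's theorem, and $[\psi']_{C^\alpha}\lesssim\lv^2$.

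In (iv) the two tangential directions give $\tau^{-2}$, and the normal component of $\partial_\tau v$ is $-(v\cdot n_\Gamma-V_\Gamma)/\tau$.
\end{proof}

\subsection{Properties of the collision operator}

For hard spheres, Carleman's representation takes the symmetric form
\begin{equation}\label{carleman}
\Qg(F_1,F_2)(v)=2\iint F_1(v+\xi)F_2(v+\xi')\,\delta(\xi\cdot\xi')\dd\xi\dd\xi'.
\end{equation}
Part (ii) of the next lemma is a pointwise relative of the smoothing property of Lions \cite{L}.

\begin{lemma}\label{lem:Q}
Let $0<\beta'<\beta$ and $|F_2|\le e^{-\beta|v|^2}$.

\noindent{\rm(i)} For some $c>0$,
\[
e^{\beta'|v|^2}|\Qg(F_1,F_2)(v)|\lesssim\int\frac{e^{-c|u-v|^2}}{|u-v|}e^{\beta'|u|^2}|F_1(u)|\dd u .
\]

\noindent{\rm(ii)} If also $|F_1|\le e^{-\beta|v|^2}$, then $|\Qg(F_1,F_2)|\lesssim\lv e^{-\beta|v|^2}$, and for $|v-\tilde v|\le1$,
\[
|\Qg(F_1,F_2)(v)-\Qg(F_1,F_2)(\tilde v)|\lesssim\big(\lv|v-\tilde v|\big)^{1/2}.
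\]
\end{lemma}

\begin{proof}
Put $u=v+\xi$ and $s=v\cdot\xi/|\xi|$. The $\xi'$ integral in \eqref{carleman} is at most $C|\xi|^{-1}e^{-\beta s^2}$, and $|u|^2-|v|^2=2s|\xi|+|\xi|^2$. The form $\beta s^2+\beta'(2s|\xi|+|\xi|^2)$ is positive definite, which proves (i). The first bound in (ii) follows from conservation of energy.

For the second bound we write $\Qg(F_1,F_2)(v)=\pi^{-1}\int_\R I(\lambda,v)\dd\lambda$, where
\[
I(\lambda,v)=e^{i\lambda|v|^2}\iint\big(F_1(u)e^{-i\lambda u\cdot v}\big)\big(F_2(u_*)e^{-i\lambda u_*\cdot v}\big)e^{i\lambda u\cdot u_*}\dd u\dd u_* .
\]
By Plancherel's theorem, the bilinear form with kernel $e^{i\lambda u\cdot u_*}$ has norm $C|\lambda|^{-3/2}$ on $L^2\times L^2$. The formula is therefore Fourier inversion for smooth $F_i$, and it extends to general $F_i$ by (i) and dominated convergence. The same bound gives
\[
|I(\lambda,v)-I(\lambda,\tilde v)|\lesssim\big(1\wedge|\lambda|^{-3/2}\big)\big(1\wedge|\lambda|\lv|v-\tilde v|\big).
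\]
We conclude by integrating in $\lambda$.
\end{proof}

For $f=F-M$, equation \eqref{BE} becomes
\begin{equation}\label{feq}
\big(\partial_t+v\cdot\nabla_x+\nu(F)\big)f=S(f):=Kf+\Qg(f,f),\qquad Kf=2\Qg(f,M)-\nu(f)M .
\end{equation}
By Lemma \ref{lem:Q}, $wKw^{-1}$ has a kernel bounded by $Ce^{-c|u-v|^2}/|u-v|$, and
\begin{equation}\label{Sbound}
w|S(f)|\lesssim\|wf\|_\infty+\lv\|wf\|_\infty^2 .
\end{equation}
There is $0<c_0\le1$ such that $\nu(F)\ge2c_0\lv$ whenever $\|wf\|_\infty$ is small.

\begin{lemma}\label{lem:vapor}
Let $h$ be admissible on $[0,T]$ with $\rho(H)\le A$, and let $0<\beta\le\frac14$. Let $F\le Ae^{-2\beta|v|^2}$ be a vapor on $[0,T_0]$, where $T_0\ge0$. There are $T_1,A'$, depending only on $A,\beta$, such that $F$ extends uniquely to a vapor $F\le A'e^{-\beta|v|^2}$ up to time $T\wedge(T_0+T_1)$.

Suppose in addition that $w|F-M|\le\eta$ on $[0,T_0]$ and $|\rho(H)-\rho_*|\le\eta$ on $[0,T]$, with $\eta$ small. Then $w|F-M|\le2\eta$ on the extension, after decreasing $T_1$ independently of $\eta$.
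\end{lemma}

\begin{proof}
Given $G\ge0$, solve $(\partial_t+v\cdot\nabla_x+\nu(G))F=\Qg(G,G)$ along rays, with boundary value $g\mu$ and the given value at time $T_0$. Put $\varpi=\exp(-(2\beta-N(t-T_0))\lv^2)$ and $T_1=\beta/N$. Then
\[
\Qg(\varpi,\varpi)=\nu(\varpi)\varpi\lesssim\lv\varpi,\qquad \int_{T_0}^t\lv\varpi(s)\dd s\le\frac{\varpi(t)}N .
\]
Choose $C_0$ and then $N$ large. The map $G\mapsto F$ preserves $\{0\le G\le C_0\varpi\}$ and contracts the norm $\sup|G|/\varpi$. The same estimate on short intervals gives uniqueness. In the second case $F-M$ is driven by $S(G-M)$. By \eqref{Sbound} and $\nu(G)\ge2c_0\lv$, the bound $w|G-M|\le2\eta$ implies $w|F-M|\le\eta+CT_1\eta+C\eta^2\le2\eta$.
\end{proof}

\subsection{Linear parabolic estimates}

We use the following classical results; see \cite[Chapter IV]{LSU} and \cite[Chapter 6]{PS} for (i) and (ii), and \cite{T} for (iii).

\begin{lemma}\label{lem:parabolic}
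{\rm(i)} Let $\cL=\cA\partial_t-\mathbf{a}:\nabla^2$ be uniformly parabolic with continuous coefficients on $[T_0,T_0+T_1]\times\Sigma$. For $N\in L^p$ and $u(T_0)\in C^2$, the equation $\cL u=N$ has a unique solution with $U[u]\in L^p$, and
\[
\|U[u]\|_{L^p}\lesssim\|N\|_{L^p}+\|u(T_0)\|_{C^2}.
\]
The constant depends only on the bounds, the ellipticity and the modulus of continuity of the coefficients, and on an upper bound for $T_1$.

\noindent{\rm(ii)} For $c_1\partial_t-c_2\Delta_\Sigma+1$, with constants $c_1,c_2>0$, the same estimate holds uniformly in $T_1$.

\noindent{\rm(iii)} Let $\gamma<s<1$. If a continuous function on a box in $\R^3$ satisfies $\|\varphi(\cdot+k)-\varphi\|_{L^p}\le|k|^s$ on the overlap for all small $k$, then $[\varphi]_{C^{s-\gamma}}\lesssim1$.
\end{lemma}

\section{Lipschitz estimate of the flux and local well-posedness}\label{sec:local}

In this section we prove Theorem \ref{thm:local}. Section \ref{sec:twopoint} estimates the last term of \eqref{G}. Section \ref{sec:linearize} shows that $\cG$ is a parabolic operator up to terms of lower order. The fixed point argument is in Section \ref{sec:prooflocal}.

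\subsection{Preparation for the flux term}\label{sec:twopoint}

\begin{proposition}\label{prop:twopoint}
For $i=1,2$, let $h^i$ be admissible on $[0,T]$ and let $F^i$ be a vapor for $h^i$. Suppose that, for some $A\ge1$ and $0<\beta\le\frac12$,
\begin{equation}\label{A}
T+\|U[h^i]\|_{C^\alpha(\Sigma_T)}\le A,\qquad F^i,\ F_0^i,\ |\nabla_xF_0^i|\le Ae^{-\beta|v|^2}.
\end{equation}
Let $z^i$ be the point of the $i$-th interface above $\zeta^i\in[0,T]\times\Sigma$, let $b^i=b^i(z^i,v)$, and set
\[
\Lambda=\big(1+\|h^1\|_{X_T}+\|h^2\|_{X_T}\big)\big(|\zeta^2-\zeta^1|+\|h^2-h^1\|_{W_T}\big)+\|e^{\beta|v|^2}(F_0^2-F_0^1)\|_\infty .
\]
Then, with a constant depending only on $A$ and $\beta$,
\begin{equation}\label{twopoint}
\int(b^1\wedge b^2)^+\,|F^2(z^2,v)-F^1(z^1,v)|\dd v\lesssim\Lambda .
\end{equation}
For $\zeta^1=\zeta^2$ we also have $\|F^2-F^1\|_{L^1([0,T]\times\T\times\R^3)}\lesssim\Lambda$.
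\end{proposition}

It matters in Section \ref{sec:global} that the $X_T$ norms enter $\Lambda$ only linearly.

\begin{proof}
We may assume that $\Lambda$ is small and that $t^1\le t^2$.

\textit{Step 1: translation.}
Let $a=(a_0,a')=z^2-z^1$; for the $L^1$ bound take $a=0$ instead. Replace $d^2,g^2,F^2$ by $d^2(\cdot+a)$, $g^2(\cdot+a)$, $F^2(\cdot+a)$. The second vapor now starts at time $-a_0$, so $\tb^2\in[0,t+a_0]\cup\{\infty\}$. We compare the two vapors at the same point $z$, for $0\le t\le t^1$. Write $\delta F=F^2-F^1$, and similarly $\delta d$ and $\delta g$. With $\fd=\|\delta d\|_\infty$ and $G=1+|D\rho(H^1)|$ we have
\begin{equation}\label{small}
\|\delta d\|_{C^{1-\gamma}}+\fd\|G\|_{L^p}+a_0\big(1+\|\nabla_{t,x}d^2\|_{C^{1-\gamma}}\big)+\|\delta g\|_{L^p(\{d^2=0\})}\lesssim\Lambda .
\end{equation}
The first three terms are bounded by \eqref{embed}. For the last one, put $X=y+h^2(t+a_0,y)n(y)$. At the point $(t,X-a')$,
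\[
\delta g=\rho(H^2)(t+a_0,y)-\rho(H^1)\big(t,\pi(X-a')\big).
\]
The maps $(t,y)\mapsto(t+(1-s)a_0,\pi(X-sa'))$, $0\le s\le1$, are injective with Jacobian close to one. Integrating in $s$ gives $\|\delta g\|_{L^p}\lesssim\|h^2-h^1\|_{W_T}+|a|\|G\|_{L^p}$.

We measure $\delta F(z,\cdot)$ in the Morrey norm
\[
\|\varphi\|_*=\sup_B\varrho^{-3/2}\int_Be^{\beta|v|^2/2}|\varphi|\dd v,
\]
where $B$ ranges over the balls of radius $\varrho\le1$. Lemma \ref{lem:Q}(i) and a dyadic decomposition in $|u-v|$ give
\begin{equation}\label{morrey}
|\Qg(\delta F,F^1+F^2)|+|\nu(\delta F)|F^2\lesssim e^{-\beta|v|^2/2}\|\delta F\|_* .
\end{equation}

\textit{Step 2: comparison along one ray.}
Let $\underline d=d^1\wedge d^2$. We consider two situations: $\underline d(z)>0$ and $t>0$; or $z=z^1$ and $b^1,b^2>0$. In both, $\tb^1,\tb^2>0$. Fix a ball $B$ with center $v_0$ and radius $\varrho\le1$, and put
\[
R=2+|v_0|,\qquad \vartheta=\frac{\kappa_0}{AR},\qquad \tau_0=\frac{c\,\underline d(z)^\theta}{R},
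\]
where $c=c(A)$ is small. For $v\in B$ let $t_-\le t_+$ be the two hitting times, and define
\[
t_*=\max\Big\{\frac{t_-}{1-\vartheta},\tau_0\Big\},\qquad \chi(\tau,v)=\one_{\{t_-\le\tau\le t_+\wedge t_*\}}.
\]
Up to the backward time $t\wedge t_-$ we have
\[
(\partial_t+v\cdot\nabla_x+\nu(F^1))\delta F=\Qg(\delta F,F^1+F^2)-\nu(\delta F)F^2 .
\]
Since $\nu(F^1)\ge0$, \eqref{morrey} gives
\begin{equation}\label{ray}
|\delta F(z,v)|\le\cR+C\mathcal{I},\qquad \mathcal{I}=e^{-\beta|v|^2/2}\int_0^{t\wedge t_-}\|\delta F(z-\tau\bv)\|_*\dd\tau,
\end{equation}
where $\cR$ is the value of $|\delta F|$ at the far end of this segment. We claim that for almost every $v\in B$,
\begin{equation}\label{R}
\cR\lesssim R\,e^{-\beta|v|^2}\big(\Lambda+\cR_1+\dots+\cR_5\big),
\end{equation}
where
\begin{gather*}
\cR_1=\one_{\tb^2\le t}\,|\delta g(z-\tb^2\bv)|,\qquad \cR_2=\int_0^t\chi(\tau,v)\,G\big(t-\tau,\pi(x-\tau v)\big)\dd\tau,\\
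\cR_3=\int_0^t\one_{\tau\ge\tau_0/2}\,\chi(\tau,v)\frac{\dd\tau}\tau,\qquad \cR_4=\chi(t,v),\qquad \cR_5=\one_{t<\tb^2\le t+a_0}.
\end{gather*}
Step 3 shows that $x-\tau v$ lies in $\{|r|\le2r_0\}$ when $\chi=1$, so $\cR_2$ is well defined.

We always have $\cR\lesssim e^{-\beta|v|^2}$. Suppose first that $t_->t$. Then either $\cR_5=1$, or both rays reach their initial times and \eqref{A} gives $\cR\lesssim R\Lambda e^{-\beta|v|^2}$. If $t_-\le t$, there are three cases.
\begin{itemize}
\item $t_+\le t_*\wedge t$. Both rays end on an interface. We integrate $\bv\cdot\nabla_{t,x}g^1$ and the collision term over $[t_-,t_+]$. This gives \eqref{R} with $\cR_1+\cR_2$.
\item $t_*\le t$ and $t_*<t_+$. Then $\chi=1$ on $[(1-\vartheta)t_*,t_*]$, so $R\,\cR_3\gtrsim1$.
\item $t<t_*\wedge t_+$. Then $\cR_4=1$.
\end{itemize}
This proves \eqref{R}.

\textit{Step 3: the support of $\chi$ is a thin layer.}
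Let $\chi(\tau,v)=1$ with $\tau\le t$, and put $J=[(1-\vartheta)\tau,\tau]$. For the interface that is hit later, $d^j(z-s\bv)\ge0$ on $J$. For the one that is hit first, $\psi(s)=d^i(z-s\bv)$ is nonpositive somewhere on $J$. This is clear if $t_-\in J$. Otherwise $\tau\le\tau_0$. Then $\psi'\le-\underline d(z)/\tau_0$ at some point of $(0,t_-)$, while $\psi'$ oscillates by at most $CR^{1+\alpha}\tau_0^\alpha\le\underline d(z)/\tau_0$ on $[0,\tau]$. So $\psi$ is nonincreasing there, and $\psi(\tau)\le0$. It follows that
\begin{equation}\label{layer}
\Big|\min_{s\in J}d^1(z-s\bv)\Big|\le\fd(\tau):=\sup\big\{|\delta d(z')|:|z'-z|\le R\tau,\ 0\le t'\le t\big\}\le\fd .
\end{equation}
The part of the ray over $J$ has spatial length at most $\kappa_0$. Hence $x-\tau v=y+rn(y)$ with $|r|\le2r_0$.

Now fix $\tau$ and $y$, and vary $r$. The point $x-sv$ moves with velocity $(s/\tau)n(y)$. By Lemma \ref{lem:geometry}(i), the minimum in \eqref{layer} decreases in $r$ with slope at least $\frac14$. So $r$ is confined to an interval of length $8\fd(\tau)$. Moreover $y$ is confined to a set of area $C(\tau\varrho)^2$, and $\mathrm{d}v\lesssim\tau^{-3}\dd r\dd S(y)$. H\"older's inequality gives, for $q=p$ and $q=\infty$,
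\begin{equation}\label{thin}
\int_B\chi(\tau,v)\,|\varphi(\pi(x-\tau v))|\dd v\lesssim\varrho^{3/2}\,\fd(\tau)\,\tau^{-1-2/q}\|\varphi\|_{L^q(\Sigma)}.
\end{equation}
In the same way Lemma \ref{lem:geometry}(iv) gives, for any interval $I$,
\begin{equation}\label{hits}
\int_B\one_{\tb^2\in I}\,|\varphi(z-\tb^2\bv)|\dd v\lesssim\varrho^{3/2}\int_I\bar b(\tau)\,\tau^{-1-2/q}\|\varphi\|_{L^q(\Gamma^2(t-\tau))}\dd\tau .
\end{equation}
Here $\bar b(\tau)\lesssim R$ is the supremum of $|b^2(z-\tau\bv,v)|$ over the $v\in B$ with $\tb^2=\tau$. Finally, we note that
\begin{equation}\label{integrable}
\tau^{s-1-2/p}\in L^{p/(p-1)}(0,A)\qquad\text{for } s>\gamma .
\end{equation}

\textit{Step 4: interior points.}
Let $\underline d(z)>0$ and $t>0$. If $t_-\le\tau$, then $1\lesssim R\,\tau^\theta\underline d(z)^{-\theta}$ by Lemma \ref{lem:geometry}(iii). We insert this factor in $\cR_1,\cR_2,\cR_4,\cR_5$. We then apply \eqref{thin} and \eqref{hits}, with $q=p$ for $\cR_1,\cR_2$ and $q=\infty$ for the other terms. By \eqref{small} and \eqref{integrable}, up to factors $R^C\varrho^{3/2}$,
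\begin{gather*}
\int_B(\cR_1+\cR_2)\lesssim\Lambda\underline d^{-\theta},\qquad \int_B\cR_3\lesssim\fd\int_{\tau_0/2}^\infty\frac{\dd\tau}{\tau^2}\lesssim\Lambda\underline d^{-\theta},\\
\int_B(\cR_4+\cR_5)\lesssim(\fd+a_0)\,t^{\theta-1}\underline d^{-\theta}.
\end{gather*}
The Gaussian in \eqref{R} absorbs the powers of $R$. Therefore $\|\cR\|_*\lesssim\Lambda t^{\theta-1}\underline d^{-\theta}$.

Let $N=\sup_ze^{-\lambda t}t^{1-\theta}\underline d(z)^\theta\|\delta F(z)\|_*$, which is finite. At every point of both closed domains, Lemma \ref{lem:geometry}(ii) gives
\begin{equation}\label{I}
\|\mathcal{I}\|_*\lesssim N\int_0^te^{\lambda(t-\tau)}(t-\tau)^{\theta-1}\tau^{-\theta}\dd\tau\lesssim Ne^{\lambda t}\big(1\wedge(\lambda t)^{\theta-1}\big).
\end{equation}
So \eqref{ray} yields $N\lesssim\Lambda+\lambda^{\theta-1}N$, and $N\lesssim\Lambda$ for a fixed large $\lambda$. The weight $t^{\theta-1}\underline d^{-\theta}$ is integrable, and the two domains differ by a set of volume $O(\fd)$. This proves the $L^1$ bound.

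\textit{Step 5: the boundary point.}
Let $z=z^1$, so that $d^1(z)=d^2(z)=0$ and $\tau_0=0$. By \eqref{I}, $\mathcal{I}$ contributes $O(\Lambda)$ to \eqref{twopoint}. For $\cR$ we now have three additional facts:
\[
b^1\wedge b^2\lesssim R^2\tau^\alpha\ \text{ if } t_-\le\tau,\qquad \fd(\tau)\lesssim\Lambda R\,\tau^{1-\gamma},\qquad \bar b(\tau)\lesssim R^2\tau^{1-\gamma}\|\nabla_{t,x}d^2\|_{C^{1-\gamma}}.
\]
The first is Lemma \ref{lem:geometry}(iii), the second follows from $\delta d(z)=0$, and the third follows from Rolle's theorem. The weight in \eqref{twopoint} thus supplies a factor $\tau^\alpha$.

The terms $\cR_1$ and $\cR_2$ contribute $O(\Lambda)$, by \eqref{small} and \eqref{integrable} with $s=\alpha$; for $\cR_2$ we use only $\fd(\tau)\le\fd$. Up to powers of $R$, the terms $\cR_3,\cR_4,\cR_5$ contribute
\[
\Lambda\int_0^t\tau^{\alpha-\gamma-1}\dd\tau+\Lambda t^{\alpha-\gamma}+\|\nabla_{t,x}d^2\|_{C^{1-\gamma}}\int_t^{t+a_0}\tau^{\alpha-\gamma}\dd\tau\lesssim\Lambda .
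\]
Summing over a cover of $\R^3$ by unit balls, we obtain \eqref{twopoint}.
\end{proof}

\subsection{Preparation for the interface equation}\label{sec:linearize}

For an admissible $h$ and its vapor, define $\cL_h=\cA[h]\partial_t-\mathbf{a}[h]:\nabla^2$, where
\[
\cA[h]=\rho_c-\rho(H)\int_{b<0}\mu\dd v-\int_{b>0}F\dd v,\qquad \mathbf{a}[h]=\rho'(H)\Big(\int b^-\mu\dd v\Big)\frac{\partial H}{\partial(\nabla^2h)} .
\]
Thus $\cA$ is the jump of the density across the interface, and $\cL_h$ is parabolic when $\cA>0$.

\begin{corollary}\label{cor:linear}
In the setting of Proposition \ref{prop:twopoint}, let $\delta$ denote the value for $h^2$ at $\zeta^2$ minus the value for $h^1$ at $\zeta^1$. Then
\begin{align}
\big|\delta\cG-\cA[h^1]\,\delta(\partial_th)+\mathbf{a}[h^1]:\delta(\nabla^2h)\big|&\lesssim\Lambda+|\delta(\nabla h)|+|\delta U|^2,\label{taylor}\\
|\delta\cA|+|\delta\mathbf{a}|&\lesssim\Lambda^{1/2}+|\delta U|,\label{coeff}
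\end{align}
where the coefficients in \eqref{taylor} are taken at $\zeta^1$. For a single pair satisfying \eqref{A}, we have $\cG[h]\in W^{1,p}([0,T]\times\Sigma)$ and
\begin{equation}\label{DG}
|D\cG[h]-\cL_hDh|(t,y)\lesssim1+\|h\|_{X_t}\qquad\text{almost everywhere}.
\end{equation}
The constants depend only on $A$ and $\beta$.
\end{corollary}

\begin{proof}
The first two terms of $\cG$ are smooth functions of $(y,U)$, and Taylor's formula applies to them. For the third term put $s=|\zeta^2-\zeta^1|+|\delta U|$, so that $|\delta b|\lesssim\lv s$. Since $|\mathbf{n}|\ge1$, the set $\{|b^i|\le\kappa\lv\}$ has Gaussian measure $O(\kappa)$. Splitting at $b^1\wedge b^2=\Lambda^{1/2}\lv$ and using \eqref{twopoint}, we get
\[
\int_{b^1,b^2>0}\lv|\delta F|\dd v\lesssim\Lambda^{1/2}.
\]
The set where exactly one $b^i$ is positive has Gaussian measure $O(s)$. These two facts give \eqref{coeff}. Where both $b^i$ are positive,
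\[
b^2F^2-b^1F^1=(\delta b)F^1+(\delta b)^+\delta F+(b^1\wedge b^2)\delta F .
\]
Therefore
\[
\delta\int b^+F\dd v=\int_{b^1>0}(\delta b)F^1\dd v+O\big(s^2+s\Lambda^{1/2}+\Lambda\big).
\]
Since $\delta b=v\cdot\delta\mathbf{n}-\delta(\partial_th)$, this proves \eqref{taylor}.

Now take $h^1=h^2=h$ and $T=\max\{t^1,t^2\}$. By \eqref{taylor}, the difference quotients of $\cG[h]$ are bounded in $L^p$. Divide \eqref{taylor} by $|\zeta^2-\zeta^1|$ and let $\zeta^2\to\zeta^1$. By \eqref{embed}, $|\delta U|^2=o(|\zeta^2-\zeta^1|)$ and $|D\nabla h|\lesssim\|h\|_{X_t}$. We obtain \eqref{DG}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}\label{sec:prooflocal}

\textit{Step 1: the initial velocity.}
At $t=0$, \eqref{G} is a scalar equation for $\dot h_0(y)$. Taking $b$ as a variable of integration shows that its left side is smooth in $(y,\dot h_0)$. Its derivative in $\dot h_0$ is $\cA$, which has a positive lower bound by \eqref{light}. So there is exactly one root, and it is smooth. We thus have a solution on $[0,T_0]$ with $T_0=0$.

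\textit{Step 2: extension.}
We show that \emph{a solution on $[0,T_0]$ with $\cA[h](T_0,\cdot)>0$ extends to a longer interval}. Extend $h$ to $h^*\in X_{T_0+1/2}$ by
\[
h^*(T_0+t)=3h(T_0-t)-2h(T_0-2t).
\]
For $T=T_0+T_1$ with $T_1$ small, let
\[
\mathcal{B}=\{k\in X_T:\ k=0\text{ for }t\le T_0,\ \|k\|_{X_T}\le1\}.
\]
This set is complete for the $W_T$ norm. For $k\in\mathcal{B}$ we have $|U[k]|\lesssim T_1^{1-\gamma}$, so $h^*+k$ is admissible. Lemma \ref{lem:vapor} provides its vapor, and \eqref{A} holds uniformly in $k$ and $T_1$.

By \eqref{coeff}, the coefficients of $\cL_h$ at time $T_0$ are H\"older continuous. Mollifying them, we find a smooth time-independent operator $\cL$ whose coefficients are $\kappa$-close to them. Its constant in Lemma \ref{lem:parabolic}(i) does not depend on $\kappa$ or $T_1$. By \eqref{coeff} again, the coefficients of $\cL-\cL_{h^*+k}$ are $O(\kappa+T_1^{1/2})$ on $[T_0,T]$.

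Define $\tilde k$ by
\[
\cL\tilde k=N[k]:=\cL k-\cG[h^*+k]\ \text{ for }t\ge T_0,\qquad \tilde k=0\ \text{ for }t\le T_0 .
\]
The function $N[k]$ belongs to $W^{1,p}$ and vanishes at $T_0$, so $\|N[k]\|_{L^p}\le T_1\|DN[k]\|_{L^p}$. Applying Lemma \ref{lem:parabolic}(i) to $\tilde k$ and to its difference quotients gives
\[
\|\tilde k\|_{X_T}\lesssim(1+C_\kappa T_1)\|DN[k]\|_{L^p}.
\]
By \eqref{DG}, we have pointwise
\[
DN[k]=(\cL-\cL_{h^*+k})Dk-\cL_{h^*+k}Dh^*+O_\kappa(1).
\]
Hence $\|\tilde k\|_{X_T}\le C\kappa+o(1)$ as $T_1\to0$, uniformly on $\mathcal{B}$.

For $k^1,k^2\in\mathcal{B}$, we use \eqref{taylor} with $\zeta^1=\zeta^2$, together with \eqref{embed}:
\[
|N[k^2]-N[k^1]|\lesssim(\kappa+T_1^{1/2})\,|U[k^2-k^1]|+\|k^2-k^1\|_{W_T}.
\]
Therefore $\|\tilde k^2-\tilde k^1\|_{W_T}\lesssim(\kappa+T_1^{1/p})\|k^2-k^1\|_{W_T}$. We fix $\kappa$ small and then $T_1$ small. The map $k\mapsto\tilde k$ is a contraction of $\mathcal{B}$. Its fixed point satisfies $\cG[h^*+k]=0$ and $\cA>0$ on $[T_0,T]$.

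\textit{Step 3: uniqueness and stability.}
Let $(F,h)$ be any solution with $\cA[h]>0$ on $[0,T]$. Put $u=\tilde h-h$, and let $\epsilon$ be the bracket on the right of \eqref{lipschitz}. We may assume that $\epsilon$ is small. As long as $|U[u]|\le\kappa$, \eqref{taylor} gives
\[
|\cL_hu|(t,y)\lesssim\kappa|U[u]|+\|u\|_{W_t}+\epsilon .
\]
For small $\kappa$, Lemma \ref{lem:parabolic}(i) then gives $\|u\|_{W_t}^p\lesssim\epsilon^p+\int_0^t\|u\|_{W_s}^p\dd s$. By Gronwall's inequality $\|u\|_{W_t}\lesssim\epsilon$. Interpolation with the $X_T$ bounds yields $|U[u]|\lesssim\epsilon^{1-\gamma}$, which is less than $\kappa/2$. By continuity the estimate holds up to time $T$. The bound on $\tilde F-F$ is the last statement of Proposition \ref{prop:twopoint}. For equal data $\epsilon=0$ by Step 1, and uniqueness follows. \qed

\section{Uniform-in-time H\"older estimate and stability}\label{sec:global}

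In this section we prove Theorem \ref{thm:global}, whose hypotheses we assume throughout. Let $f=F-M$. Since $\int b\mu\dd v=-\partial_th$, equation \eqref{G} becomes
\begin{equation}\label{heq}
(\rho_c-\rho_*)\partial_th-(\rho(H)-\rho_*)\int b^-\mu\dd v+\int b^+f\dd v=0 .
\end{equation}
For small $\e$, \eqref{light} holds, and \eqref{heq} at $t=0$ gives $\|\dot h_0\|_{C^3}\lesssim\e$.

Write $\|\cdot\|_{\alpha,t}$ for the norm of $C^\alpha([t-1,t]\times\Sigma)$. We consider a solution on $[0,T]$ such that
\begin{equation}\label{boot}
\e+\sup_{0\le t\le T}\big(\|wf(t)\|_\infty+\|U[h]\|_{\alpha,t}\big)\le\eta,
\end{equation}
with $\eta$ small. Unless we say otherwise, constants do not depend on $T$. The quantities that will decay are
\begin{align*}
Y(t)&=\|wf(t)\|_\infty+\|\partial_th\|_{\alpha,t}+\|H-H_*\|_{\alpha,t},\\
Z(t)&=\e e^{-c_0t}+\sup_{0\le s\le t}e^{-c_0(t-s)}Y(s).
\end{align*}
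By \eqref{boot}, $Z\lesssim\eta$. With $E(\tau)=\exp(-\int_0^\tau\nu(F)(z-s\bv,v)\dd s)\le e^{-2c_0\lv\tau}$, equation \eqref{feq} gives
\begin{equation}\label{duhamel}
\begin{split}
f(z,v)={}&\one_{\tb\le t}\,E(\tb)\,(g-\rho_*)(z-\tb\bv)\,\mu(v)+\one_{\tb=\infty}E(t)f_0(x-tv,v)\\
&+\int_0^{t\wedge\tb}E(\tau)S(f)(z-\tau\bv,v)\dd\tau .
\end{split}
\end{equation}
We call these the boundary, initial and collision terms. Each integrand is bounded by $CZ(t)e^{-c_0\tau}\lv w^{-1}$, where $\tau$ is the backward time of its end point.

\subsection{Preparation for the velocity averages}

The next estimate uses no regularity of $g$.

\begin{lemma}\label{lem:mixing}
Let $z_1,z_2$ lie in $\{d\ge0\}$, with $|z_1-z_2|\le\kappa\le1$ and $t=\max\{t_1,t_2\}\le T$. If $\varphi$ is $1$-Lipschitz and $|\varphi|\le\lv$, then
\begin{equation}\label{interior}
\Big|\int\varphi\,(f(z_1)-f(z_2))\dd v\Big|\lesssim Z(t)\big(\kappa^{1/7}+\kappa^{1/3}d(z_1)^{-1/2}\big).
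\end{equation}
If both points lie on the interface, then
\begin{equation}\label{fluxholder}
\Big|\int b^+(z_1,v)(f(z_1)-f(z_2))\dd v\Big|\lesssim Z(t)\kappa^{4\alpha/3}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\kappa$ is small. Put $\tau_1=\kappa^{2/3}$ and
\begin{gather*}
\cS=\{v:\tb(z_1,v)\wedge\tb(z_2,v)\le4\tau_1\},\\
\Xi=\sup_{|z-\tilde z|\le\kappa,\ v\in\R^3}d(z)^{1/2}\,\frac{|\nu(F)(z,v)-\nu(F)(\tilde z,v)|}{\lv}<\infty .
\end{gather*}
In Steps 1--3 we prove that
\begin{equation}\label{claim}
\Big|\int\varphi\,(f(z_1)-f(z_2))\dd v\Big|\lesssim Z(t)\Big(\kappa^{1/7}+\Xi+\int_{\cS}|\varphi|e^{-|v|^2/4}\dd v\Big).
\end{equation}
If $t\le4\tau_1$, then $f(z_i,v)=f_0(x_1,v)+O(Z\tau_1\lv w^{-1})$ for $v\notin\cS$, and \eqref{claim} follows. So let $t_1,t_2\ge3\tau_1$.

\textit{Step 1: matching the end points.}
Insert \eqref{duhamel}, and split $\varphi$, $g-\rho_*$, $f_0$ and $S(f)$ into positive and negative parts. This preserves their moduli of continuity in $v$. We obtain finitely many pairs of integrals $I_1,I_2$, based at $z_1,z_2$, with nonnegative integrands. By symmetry it is enough to bound $I_1-I_2$ from above.

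Let $L=C|\log\kappa|$ with $C$ large. In $I_1$ we discard $|v|>L$, $\tau>L$ and $\tau<3\tau_1$; the cost is allowed in \eqref{claim}. For a remaining end point $z'=z_1-\tau\bv$, define $\tilde\tau,\tilde v$ by $z'=z_2-\tilde\tau(1,\tilde v)$. Then
\begin{equation}\label{shift}
|\tilde\tau-\tau|\le\kappa,\qquad |\tilde v-v|\lesssim L\kappa/\tau_1=L\kappa^{1/3}.
\end{equation}
The point $z_1-s\bv$ is within distance $\kappa(1-s/\tau)$ of the corresponding point of the segment from $z_2$ to $z'$. Let $C_1$ be the Lipschitz constant of $d$. We call $z'$ \emph{safe} if
\begin{equation}\label{safe}
d(z_1-s\bv)>C_1\kappa(1-s/\tau)\qquad\text{for all }\tau_1\le s<\tau .
\end{equation}
In that case the segment from $z_2$ lies in $\{d>0\}$ at all backward times in $[2\tau_1,\tilde\tau)$. In particular, distinct safe points of the interface give distinct $\tilde v$. If also $\tilde v\notin\cS$, then $z'$ is an end point that occurs in $I_2$.

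\textit{Step 2: almost all end points are safe.}
We claim that the velocities $|v|\le L$ with an unsafe end point have measure $O(L^C\kappa^{1/3})$. Here $\tau$ is fixed for the initial and collision terms, and $\tau=\tb(z_1,v)$ for the boundary term.

Cover $\{|v|\le L\}$ by cubes, and $[\tau_1,L\wedge t_1]$ by intervals $J$, all of size $c/L$. There are $O(L^C)$ pairs. Consider a pair in which \eqref{safe} fails at some $s\in J$. For small $c$, Lemma \ref{lem:geometry}(i) gives a unit vector $n_0$ with $n_0\cdot\nabla_xd(z_1-s\bv)\le-\frac12$ for all $s\in J$ and all $v$ in the doubled cube. Restrict $v$ to a line parallel to $n_0$, with coordinate $\xi=v\cdot n_0$, and put $\psi(s,\xi)=d(z_1-s\bv)$. Then
\[
\partial_\xi\psi\ge s/2\ge\tau_1/2 .
\]
When $\tau$ is fixed, we replace $J$ by $J\cap[0,\tau]$. If $J\subset[0,\tau]$, the failure of \eqref{safe} means $0\le\min_J\psi(\cdot,\xi)\le C_1\kappa$. This confines $\xi$ to an interval of length $2C_1\kappa/\tau_1$.

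In the remaining case $\tau=\tb\in J$. Let $\Phi(\xi)=1/\inf\{s\in J:\psi(s,\xi)\le0\}$. This is a nonincreasing function with values in $[0,1/\tau_1]$, and $\Phi(\xi)=1/\tau$. Suppose that \eqref{safe} fails at $s$, and put $\xi'=\xi-2C_1\kappa(1/s-1/\tau)$. Then $\psi(s,\xi')\le0$, so $\Phi(\xi')\ge1/s$, and
\[
\frac{\Phi(\xi')-\Phi(\xi)}{\xi-\xi'}\ge\frac1{2C_1\kappa}.
\]
By the weak type maximal inequality for the measure $|\mathrm{d}\Phi|$, such $\xi$ have measure $O(\kappa/\tau_1)$. The claim follows from Fubini's theorem.

\textit{Step 3: comparison of the integrals.}
On the safe set we change variables from $v$ to $\tilde v$. For the initial and collision terms the Jacobian is $1+O(\kappa^{1/3})$. For the boundary term we write both integrals over $z'$, using Lemma \ref{lem:geometry}(iv). By \eqref{shift} the two densities differ by $O(L\kappa^{1/3}\tau^{-3})$, and $\int\tau^{-3}\dd\tau\dd S\lesssim L^C$ on the relevant set. In particular the part of $I_1$ where $\tilde v\in\cS$ is bounded by the right side of \eqref{claim}.

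On the rest, $g$, $f_0$ and $S(f)$ are evaluated at the same point $z'$ in $I_1$ and $I_2$. By Lemma \ref{lem:Q}(ii) and \eqref{shift}, replacing $v$ by $\tilde v$ in $\varphi$, $\mu$, $f_0$ and $S(f)$ costs $O(ZL^C\kappa^{1/6})$. The two damping factors differ by at most
\[
Ce^{-2c_0\tau}\Big(L^2\kappa^{1/3}+\Xi\lv\int_0^\tau d(z_1-s\bv)^{-1/2}\dd s\Big).
\]
By Lemma \ref{lem:geometry}(ii), the term with $\Xi$ contributes at most
\[
CZ\,\Xi\int_0^{t_1}e^{-c_0s}\int\lv^3w^{-1}|d(z_1-s\bv)|^{-1/2}\dd v\dd s\lesssim Z\,\Xi .
\]
Since $L^C\kappa^{1/6}\lesssim\kappa^{1/7}$, we have proved \eqref{claim}.

\textit{Step 4: conclusion.}
By Lemma \ref{lem:geometry}(iii), $d(z_1)\lesssim\lv\tau_1$ on $\cS$. So the last integral in \eqref{claim} is $O(\kappa^{1/3}d(z_1)^{-1/2})$. Taking $\varphi(u)=|v-u|/(2\lv)$ and using $Z\lesssim\eta$, we find $\Xi\lesssim\eta(\kappa^{1/7}+\Xi)$. Hence $\Xi\lesssim\kappa^{1/7}$, and \eqref{interior} follows.

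If both points lie on the interface, the same lemma and $|b(z_1,v)-b(z_2,v)|\lesssim\lv\kappa^\alpha$ give $b(z_1,v)\lesssim\lv^2\tau_1^\alpha$ on $\cS$. For $\varphi=c\,b^+(z_1,\cdot)$, the last integral in \eqref{claim} is then $O(\tau_1^{2\alpha})=O(\kappa^{4\alpha/3})$. Since $4\alpha/3<1/7$, this proves \eqref{fluxholder}.
\end{proof}

\subsection{Preparation for the interface}

Let $\Pi$ be the orthogonal projection of $L^2(\Sigma)$ onto $\cK$. Elements of $\cK$ satisfy $\cJ u=0$ and $\int_\Sigma u=0$. Conversely these two conditions give $\cQ(u)=0$, hence $u\in\cK$ by \eqref{stable}. The Schauder estimate and compactness therefore give
\begin{equation}\label{elliptic}
\|u\|_{C^{2,\alpha}(\Sigma)}\lesssim\|\cJ u\|_{C^\alpha(\Sigma)}+\Big|\int_\Sigma u\Big|+\|\Pi u\|_\infty .
\end{equation}
We restrict the translations $a$ to a complement of $\{a:a\cdot n\equiv0\}$. Then $a\mapsto\Pi\bar h_a$ is a local diffeomorphism onto a neighborhood of $0$ in $\cK$.

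\begin{lemma}\label{lem:interface}
Let $0\le\bar t\le T$. Choose $\bar h=\bar h_a$ with $\Pi\bar h=\Pi h(\bar t)$, and put $u=h-\bar h$. Then
\begin{align}
\|u(t)\|_{C^{2,\alpha}(\Sigma)}&\lesssim\bar Z(t):=e^{c_0(\bar t-t)}Z(\bar t),\qquad -1\le t\le\bar t,\label{ubound}\\
\|U[u]\|_{\alpha',\bar t}&\lesssim Z(\bar t).\label{gain}
\end{align}
\end{lemma}

\begin{proof}
\textit{Proof of \eqref{ubound}.} The surface $\bar h$ has curvature $H_*$ and encloses the volume $|\Omega_*|$. Hence $H-H_*=\cJ u+O(\eta\|u\|_{C^{2,\alpha}})$ in $C^\alpha(\Sigma)$. Conservation of mass gives, for $t\ge0$,
\begin{equation}\label{massu}
\iint f\dd v\dd x=(\rho_c-\rho_*)\big(|\Omega(t)|-|\Omega_*|\big)=(\rho_c-\rho_*)\int_\Sigma u+O(\eta\|u\|_\infty).
\end{equation}
Also $\|\Pi u(t)\|_\infty\lesssim\int_t^{\bar t}Y\lesssim\bar Z(t)$. So \eqref{elliptic} gives \eqref{ubound} for $t\ge0$. For $t\le0$ we have $u=h_0-\bar h+t\dot h_0$ and $|a|\lesssim\e+\|u(0)\|_\infty$. Therefore
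\begin{equation}\label{negative}
\|u(t)\|_{C^3}+\|\partial_tu\|_{C^3}\lesssim\bar Z(0),\qquad -1\le t\le0 .
\end{equation}

\textit{Proof of \eqref{gain}.} Let $\cL_*=(\rho_c-\rho_*)\partial_t-a_*\Delta_\Sigma$ with $a_*=\rho'(H_*)/\sqrt{2\pi}$. The first two terms of \eqref{heq} form a smooth function of $(y,U[h])$ that vanishes at $\bar h$. Thus
\[
\cL_*u=a_*|\mathrm{II}|^2u+P\cdot U[u]-\int b^+f\dd v,
\]
where $P=O(\eta)$ is a smooth function of $(y,U[\bar h],U[u])$. Let $\delta$ denote the difference between two points at distance at most $\kappa\le1$, with times near $t$ and at most $\bar t$. We have $|\delta b|\lesssim\lv(\kappa+|\delta U[u]|)$. So \eqref{fluxholder} and \eqref{ubound} give
\begin{equation}\label{pointwise}
|\delta(\cL_*u)|\lesssim\eta|\delta U[u]|+\bar Z(t)\kappa^{4\alpha/3}
\end{equation}
for nonnegative times. By \eqref{negative}, this remains true on all of $[-1,\bar t]$.

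Let $\Psi(t,y)=(t+k_0,\psi(y))$, where $0\le k_0\le\kappa$ and $\psi$ is a diffeomorphism of $\Sigma$ within $\kappa$ of the identity in $C^2$. On $[-1,\bar t-k_0]$ define
\[
\tilde u=e^{2c_0(t-\bar t)}(u\circ\Psi-u).
\]
Composition with $\Psi$ commutes with $U$ and $\cL_*$ up to errors $O(\kappa\bar Z)$, and $|u\circ\Psi-u|\lesssim\kappa\bar Z$. So \eqref{pointwise} and \eqref{negative} give
\[
|(\cL_*+1)\tilde u|\lesssim\eta|U[\tilde u]|+e^{c_0(t-\bar t)}Z(\bar t)\kappa^{4\alpha/3},\qquad \|\tilde u(-1)\|_{C^2}\lesssim\kappa Z(\bar t).
\]
For small $\eta$, Lemma \ref{lem:parabolic}(ii) yields $\|U[\tilde u]\|_{L^p}\lesssim Z(\bar t)\kappa^{4\alpha/3}$. Every small translation of a coordinate patch is the restriction of such a map $\psi$. Lemma \ref{lem:parabolic}(iii) with $s=4\alpha/3$ now gives \eqref{gain}.
\end{proof}

\subsection{Preparation for the linearized problem}

Let $\mathbf{L}f=Q(f,M)+Q(M,f)$. The linearization of our system at the equilibrium is
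\begin{equation}\label{linear}
\begin{gathered}
(\partial_t+v\cdot\nabla_x)f=\mathbf{L}f\ \text{ in }\Omega_*,\qquad f=\rho'(H_*)(\cJ u)\mu\ \text{ on }\Sigma\text{ for }v\cdot n<0,\\
(\rho_c-\rho_*)\partial_tu=-\int(v\cdot n)f\dd v,\qquad \iint f\dd v\dd x=(\rho_c-\rho_*)\int_\Sigma u .
\end{gathered}
\end{equation}
We use the classical fact \cite[Chapter 7]{CIP} that $-\mathbf{L}$ is nonnegative on $L^2(M^{-1}\mathrm{d}v)$, with a spectral gap above its null space $\operatorname{span}\{1,v,|v|^2\}\mu$.

\begin{lemma}\label{lem:liouville}
Let $(f,u)$ be a weak solution of \eqref{linear} on $(-t_\infty,0)$. Suppose that $wf$ and its trace are bounded, and that $\partial_tu$ and $\cJ u$ are bounded in $C^\alpha$. Suppose also that the averages of $f$ against each $\varphi\in C_c^1(\R^3)$ are uniformly continuous in $(t,x)$ for $x$ in compact subsets of $\Omega_*$. If $t_\infty<\infty$, assume that $f$ and $\cJ u$ vanish initially. Then $f=0$ and $\partial_tu=\cJ u=0$.
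\end{lemma}

\begin{proof}
Put $\hat g=\rho'(H_*)\cJ u$, $c_*=(\rho_c-\rho_*)\rho'(H_*)/\rho_*$ and $\bar f=|\Omega_*|^{-1}\iint f$. By the last identity in \eqref{linear},
\[
\mathcal{E}:=\iint\frac{f^2}M+c_*\int_\Sigma\big(|\nabla u|^2-|\mathrm{II}|^2u^2\big)=\iint\frac{(f-\bar f\mu)^2}M+c_*\cQ(u)\ge0 .
\]
On $\Sigma$ we have
\[
\int(v\cdot n)\frac{f^2}M\dd v=-2c_*\,\cJ u\,\partial_tu+\int(v\cdot n)^+\frac{(f-\hat g\mu)^2}M\dd v .
\]
Green's formula therefore gives
\begin{equation}\label{energy}
\frac{\mathrm{d}\mathcal{E}}{\mathrm{d}t}=2\iint\frac{f\,\mathbf{L}f}M-\int_\Sigma\int(v\cdot n)^+\frac{(f-\hat g\mu)^2}M\le0 .
\end{equation}
We claim that $\mathcal{E}\equiv0$. This is clear if $t_\infty<\infty$.

Let $t_\infty=\infty$. By \eqref{elliptic}, $u-\Pi u$ is bounded in $C^{2,\alpha}(\Sigma)$. So $\mathcal{E}$ is bounded, and the right side of \eqref{energy} is integrable on $(-\infty,0)$. Take a sequence of time translates of $(f,u-\Pi u)$ tending to $-\infty$. The part of $f$ orthogonal to the null space of $\mathbf{L}$ tends to zero in $L^2$, and the other part is compact by the assumption on averages. Hence a subsequence converges, locally in time, to a limit $(f^\infty,u^\infty)$. The convergence is strong in $L^2(M^{-1})$ for $f$, and in $C^2(\Sigma)$ for $u-\Pi u$.

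The function $f^\infty/\mu$ is a polynomial in $v$ and is constant along rays. Almost every ray is dense in $\T$, and so reaches $\Sigma$ in the past. Thus $|f^\infty/\mu|\le\|\hat g\|_\infty$, and the polynomial does not depend on $v$. Since $\Omega_*$ is connected, $f^\infty=c\mu$ with a constant $c$. Then $\cJ u^\infty=c/\rho'(H_*)$ and $(\rho_c-\rho_*)\int_\Sigma u^\infty=c|\Omega_*|$. These give $\cQ(u^\infty)=0$. So $\mathcal{E}(t)\to0$ as $t\to-\infty$, and the claim follows from \eqref{energy}.

From $\mathcal{E}=0$ and \eqref{stable} we get $u(t)\in\cK$. Hence $\cJ u=0$, $\bar f=0$ and $f=0$. The trace of $f$ vanishes as well, so $\partial_tu=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}

In Steps 1 and 2 we find $\eta,\lambda>0$ and $C$ such that \eqref{boot} implies
\begin{equation}\label{apriori}
Y(t)\le C\e e^{-\lambda t},\qquad 0\le t\le T .
\end{equation}
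In Step 3 we continue the solution, and in Step 4 we identify its limit.

\textit{Step 1: a normalized sequence.}
Suppose that \eqref{apriori} fails. For every large $k$ there is then a solution satisfying \eqref{boot} with $\eta=1/k$, for which $\sup_te^{t/k}Y_k(t)>k\e_k$. Choose $t_k$ at which at least half of this supremum is attained, and put $m_k=Y_k(t_k)$. Then
\begin{equation}\label{normalized}
\e_k\le\frac2km_ke^{t_k/k},\qquad Z_k(t_k+t)\le3m_ke^{|t|/k}\quad\text{for }-t_k\le t\le0 .
\end{equation}
Let $u_k$ be given by Lemma \ref{lem:interface} with $\bar t=t_k$. We shift the time by $t_k$ and set
\[
\hat f_k=f_k/m_k,\qquad \hat u_k=u_k/m_k,\qquad \hat H_k=(H_k-H_*)/m_k .
\]
Along a subsequence $t_k\to t_\infty\in[0,\infty]$, and $w\hat f_k$ and its trace converge weakly-$*$, locally in time. By \eqref{ubound}, $\hat u_k\to\hat u$ in $C^2(\Sigma)$, locally uniformly in time. By \eqref{gain} and \eqref{normalized}, $\partial_t\hat u_k$ and $\hat H_k$ are bounded in $C^{\alpha'}$ on bounded time intervals. As $\alpha'>\alpha$, they converge there in $C^\alpha$, to $\partial_t\hat u$ and $\cJ\hat u$.

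The domains converge to $\Omega_*$ in $C^1$, and the normalized quadratic terms are $O(1/k)$ on bounded time intervals. We pass to the limit in Green's formula, in \eqref{heq} and in \eqref{massu}. The limit solves \eqref{linear} on $(-t_\infty,0)$. By \eqref{normalized} and \eqref{interior} it satisfies the bounds required in Lemma \ref{lem:liouville}. If $t_\infty<\infty$, then $\e_k/m_k\to0$. In that case the limit of $\hat f_k$ has zero initial value, and $\partial_t\hat u=\cJ\hat u=0$ for $t\le-t_\infty$. We conclude that
\begin{equation}\label{weak}
\hat f_k\rightharpoonup0,\qquad \partial_t\hat u_k\to0\ \text{ and }\ \hat H_k\to0\ \text{ in $C^\alpha$ on bounded time intervals.}
\end{equation}

\textit{Step 2: uniform convergence of $\hat f_k$.}
We use \eqref{duhamel}. By \eqref{normalized} and \eqref{weak}, the boundary term, the initial term and the quadratic part of $S$ tend to zero. Thus, uniformly for bounded $t$ and all $x,v$,
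\begin{equation}\label{last}
|w\hat f_k(z,v)|\le o(1)+\int_0^{(t+t_k)\wedge\tb}e^{-2c_0\lv\tau}\,|wK\hat f_k|(z-\tau\bv,v)\dd\tau .
\end{equation}
For bounded $v$, the kernels of $wKw^{-1}$ form a relatively compact subset of $L^1_u$. So \eqref{interior} and \eqref{weak} show that $wK\hat f_k\to0$ uniformly on compact subsets of $(-t_\infty,0)\times\Omega_*\times\R^3$.

Integrate \eqref{last} over a ball of velocities. Large $\tau$ contribute little by \eqref{normalized}. By Lemma \ref{lem:geometry}(ii), so do the pairs $(\tau,v)$ for which $z-\tau\bv$ is close to the interface, and so do the times close to $0$ or $-t_k$. Hence $\int_{|v|\le R}|w\hat f_k(z,v)|\dd v\to0$ for every $R$, uniformly for bounded $t$ and up to the boundary. It follows that $wK\hat f_k\to0$ uniformly for bounded $t$ and $v$, again up to the boundary.

We insert this in \eqref{last} at $t=0$. For $|v|\le R$ the right side tends to zero, and for $|v|>R$ the integral is $O(1/R)$. Thus $\|w\hat f_k(0)\|_\infty\to0$. Together with \eqref{weak}, this contradicts $Y_k(t_k)/m_k=1$. We have proved \eqref{apriori}, and we may take $\lambda\le c_0$.

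\textit{Step 3: continuation.}
Fix $\eta$ as in \eqref{apriori}, decreasing it if necessary. If \eqref{boot} holds, then $Z(t)\lesssim\e e^{-\lambda t}$. Integrating $\partial_th$ gives $\|h(t)\|_\infty\lesssim\e$, so the translations in Lemma \ref{lem:interface} satisfy $|a|\lesssim\e$. By \eqref{gain}, the left side of \eqref{boot} is then at most $C_2\e$.

Let $T^*$ be the supremum of the times up to which the solution exists and satisfies \eqref{boot}. For $\e\ll\eta$ we have $T^*>0$, by Theorem \ref{thm:local} and Lemma \ref{lem:vapor}. Suppose that $T^*<\infty$. Then \eqref{A} holds uniformly for $T<T^*$. The coefficients of $\cL_h$ are within $C\eta$ of their equilibrium values, so the estimate of Lemma \ref{lem:parabolic}(i) holds for $\cL_h$ by absorption. Since $\cG[h]=0$, \eqref{DG} gives
\[
\|h\|_{X_t}^p\le C(T^*)\Big(1+\int_0^t\|h\|_{X_s}^p\dd s\Big),\qquad t<T^* .
\]
By Gronwall's inequality, $h\in X_{T^*}$. Lemma \ref{lem:vapor} extends the vapor to time $T^*$, and $\cG[h]=0$ there by continuity. As $\cA=\rho_c-\rho_*+O(\eta)>0$, Step 2 of Section \ref{sec:prooflocal} extends the solution beyond $T^*$.

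The norm $\|U[h]\|_{\alpha,t}$ is continuous in $t$, because $U[h]\in C^{1-\gamma}$. By the second part of Lemma \ref{lem:vapor}, the left side of \eqref{boot} stays below $C\e<\eta$ slightly beyond $T^*$. This is a contradiction, so $T^*=\infty$. Uniqueness follows from Step 3 of Section \ref{sec:prooflocal}.

\textit{Step 4: conclusion.}
Let $a(t)$ be the translation of Lemma \ref{lem:interface} for $\bar t=t$. By \eqref{apriori}, $\Pi\bar h_{a(t)}=\Pi h(t)$ converges at the rate $\e e^{-\lambda t}$. Hence $a(t)$ converges at that rate to some $a$ with $|a|\lesssim\e$. By \eqref{ubound}, $\|h(t)-\bar h_{a(t)}\|_{C^2}\lesssim\e e^{-\lambda t}$. Together with \eqref{apriori}, this proves \eqref{decay}. \qed

\end{document}
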